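# Monodromy of large subvarieties of moduli spaces of pointed curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** A subvariety of the moduli space of pointed curves of genus $g\ge 3$ determines a subgroup of the mapping class group. Suppose that the underlying curves depend on at least $2g$ moduli. We prove that this subgroup then has finite index modulo every term of the lower central series of the Torelli group, unless the marked points support a pluricanonical or principal divisor. The subvariety need not be smooth or in general position, and the bound $2g$ is sharp.

## Introduction

Let $S$ be a closed connected oriented surface of genus $g$, let $P\subset S$ be finite, and let $\Gamma=\Gamma(S,P)$ be the mapping class group. As an orbifold, the moduli space $\mathfrak M_g^P$ of $P$-pointed curves is a classifying space for $\Gamma$. For nonempty $P$ it has a cell decomposition by ribbon graphs, which Harer [14] used and which Looijenga [18] related to the Deligne–Mumford compactification. This decomposition shows that the homotopy dimension of $\mathfrak M_g^P$ exceeds its complex dimension by at most $g-1$.

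Together with the theorems of Diaz [7] and Looijenga [19], this suggests that $\mathfrak M_g$ has $g-2$ "projective" directions and $2g-1$ "affine" ones. A subvariety of dimension at least $2g$ should then contain a projective direction, and one may expect a Lefschetz theorem saying that it carries most of $\Gamma$. For a general complete intersection such a theorem is available. But the loci that occur in the theory of curves are singular and far from general, and their monodromy is usually computed one case at a time.

Our main result, Theorem (4.2), applies to all subvarieties. Let $I\subset\Gamma$ be the Torelli group, with lower central series $I=I_1\supset I_2\supset\cdots$.

> *Let $g\ge3$. If a family of $P$-pointed curves has at least $2g$ moduli, then its monodromy group has finite index in $\Gamma/I_k$ for every $k$, unless a nontrivial relation $\sum_p m_px_p\sim nK$ holds on all its members.*

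Here the moduli are counted in $\mathfrak M_g$. When $P$ is empty there are no exceptions. The hyperelliptic locus shows that $2g$ cannot be lowered. It follows from the theorem that, for almost all primes $\ell$, the base of such a family stays irreducible when we add any level structure defined by a finite $\ell$-group (5.1). On the way we prove that $2g-1$ moduli suffice for $k=1$, that is, for finite index in $\mathrm{Sp}(2g,\mathbb Z)$ (3.4). For these families this answers the question of Griffiths and Schmid [10] whether monodromy groups are arithmetic. We do not prove that the index in $\Gamma$ itself is finite. That is left as a conjecture in (5.3).

The closest published result that we know concerns divisors. Hain [12] showed that the monodromy group of a divisor has open closure in $\mathrm{Sp}(2g,\widehat{\mathbb Z})$. Luo and Watanabe [20] recently treated divisors in positive characteristic by means of a degeneration of toric rank one. Openness of the closure does not imply finite index. Finite index in $\mathrm{Sp}(2g,\mathbb Z)$ is known for particular loci, such as the hyperelliptic locus (A'Campo [1]) and strata of abelian differentials, for which Calderon and Salter [4] determined the monodromy in the mapping class group. Mondello and Salvati Manni [21] obtain it for certain subvarieties of Siegel moduli spaces from two commuting transvections. Our thresholds have also appeared before. Ciliberto, van der Geer and Teixidor [5] showed that Jacobians with extra endomorphisms have at most $2g-2$ moduli, and Pirola and Zucconi [24] found the bound $2g-1$ for curves with algebraically trivial Ceresa cycle.

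The difficulty with an arbitrary subvariety is that we do not know how its curves degenerate. We get the necessary information from one intersection number: Faber's class $\lambda_g\lambda_{g-1}$ is strictly positive on every family with at least $2g-1$ moduli (2.3). Locating this class on the boundary yields the unipotent elements needed for arithmeticity. The same class then shows that the Johnson homomorphism does not vanish on the monodromy group. The idea of using the pointwise positivity of $\lambda_g$ comes from Keel and Sadun [16], and that of moving $\lambda_g$ to the boundary from Ekedahl and van der Geer [8]. In the last step we use Hain's approach to the Torelli group [11].

Section 1 records which Chern classes of the Hodge bundle vanish on which parts of the boundary. Section 2 proves the positivity theorem, using differentials twisted by a torsion line bundle. Section 3 deals with the symplectic monodromy and section 4 with the Torelli group. Section 5 contains the application to level structures and the examples that show sharpness.

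We work over $\mathbb C$, and cohomology has rational coefficients unless stated otherwise. We assume $g\ge2$, and $g\ge 3$ from section 4 on. The set $P$ may be empty, and $\Gamma$ fixes it pointwise. We write $\Gamma_g$ for $\Gamma(S,\emptyset)$ and $V$ for $H_1(S;\mathbb Q)$, with lattice $V_{\mathbb Z}$ and intersection form $\langle\,,\rangle$.

## 1. Hodge classes on the boundary

**(1.1)** A *family* is a smooth projective family of connected curves of genus $g$ over a smooth connected quasi-projective variety $B$, with disjoint sections $x_p$, $p\in P$. Its *number of moduli* is the dimension of the image of $B$ in $\mathfrak M_g$. Its *monodromy group* $H$ is the image of $\pi_1(B)$ in $\Gamma$, and $G$ denotes the image of $H$ in $\mathrm{Sp}(V_{\mathbb Z})$.

A base change replaces $H$ by a subgroup, which has finite index if the base change is dominant. Every irreducible subvariety of $\mathfrak M_g^P$ is dominated by the base of a family. So it has a monodromy group, defined up to conjugacy and commensurability.

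A *complete model* is a stable curve $f:C\to X$ of genus $g$ over a smooth connected projective variety such that

1. $X\to\overline{\mathfrak M}_g$ is generically finite onto its image, and
2. the locus $\Delta\subset X$ of singular fibres is a divisor with simple normal crossings.

A family with $m$ moduli gives a complete model of dimension $m$: restrict to a subvariety that is generically finite over the image in $\mathfrak M_g$, and apply stable reduction and resolution of singularities. The monodromy group of this model over $X-\Delta$ is contained in the image of $H$ in $\Gamma_g$.

For the rest of this section we fix a complete model. We put $E=f_*\omega_{C/X}$ and $\lambda_i=c_i(E)\in H^{2i}(X)$.

**(1.2)** We recall the local picture at a point $o\in X$. Choose coordinates in which $\Delta$ is given by $t_1\cdots t_s=0$. The $i$th node of $C_o$ has a local equation $xy=\prod_j t_j^{m_{ij}}$, where $m_{ij}>0$ for at least one $j$. Let $v_i\in V$ be its vanishing cycle. The $v_i$ span an isotropic subspace $V_o$, whose dimension $r(o)$ is the first Betti number of the dual graph of $C_o$. With the appropriate sign convention, the monodromy around $t_j=0$ is $1+N_j$, where
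$$N_j(x)=\sum_i m_{ij}\langle x,v_i\rangle v_i .$$
Hence $N_jN_k=0$ for all $j,k$. Since $\langle x,N_jx\rangle$ is a sum of squares, the image of $N_j$ is spanned by the $v_i$ with $m_{ij}>0$. In particular,
$$V_o=\sum_j\operatorname{im}N_j .$$

Elements of $V_o^\perp$ are represented by cycles that avoid the nodes, so the periods of a section of $E$ over them are holomorphic at $o$. The resulting map $E_o\to\operatorname{Hom}(V_o,\mathbb C)$ is given by residues and is onto. Its kernel is the space of holomorphic differentials on the normalization $\tilde C_o$, and $V_o^\perp/V_o=H_1(\tilde C_o)$.

For a component $D$ of $\Delta$, let $r_D$ be the rank of the corresponding $N_j$. This is the generic value of $r$ on $D$. Let $X^c$ be the complement of the components with $r_D>0$. By the last displayed formula, $X^c$ is the locus where $r=0$, that is, where the fibre is of compact type.

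**(1.3) Lemma.** *Let $D$ be a component of $\Delta$.*

1. *$\lambda_i|_D=0$ for $i>g-r_D$.*
2. *$\lambda_g|_{X^c}=0$.*
3. *If $r$ equals $1$ everywhere on $D$, then $\lambda_{g-1}|_D=0$.*
4. *$\lambda_g\lambda_{g-1}|_D=0$.*

*Proof.* The logarithm of the monodromy around $D$ is a flat endomorphism defined near $D$, off $\Delta$. Its image is fixed by all local monodromies, so it defines a local system $W$ of rank $r_D$ on $D$. By (1.2), integration maps $E|_D$ onto the flat bundle dual to $W$. A flat bundle has no rational Chern classes in positive degree. So $E|_D$ has the same Chern classes as the kernel $E'$ of this map, which has rank $g-r_D$. This proves 1.

Over $X^c$ the lattices $H_1(C_o;\mathbb Z)$ form a local system. Taking real parts of periods identifies $E$, as a real bundle, with the dual flat real bundle. By a theorem of Sullivan [27], a flat bundle with structure group $\mathrm{SL}(n,\mathbb Z)$, $n>0$, has zero rational Euler class. This proves 2.

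In case 3 we have $W_o=V_o$ for all $o\in D$. The lattices $H_1(\tilde C_o;\mathbb Z)$ therefore form a local system of rank $2g-2$ on $D$, and $E'_o$ is the space of holomorphic differentials on $\tilde C_o$. The same argument gives $c_{g-1}(E')=0$.

Assertion 4 is due to Faber [9]. If $r_D>0$ it follows from 1. Otherwise, after a generically finite base change, $E|_D$ is the sum of the Hodge bundles of stable curves of positive genera $g_1$ and $g_2$. Each of the two terms of $\lambda_g\lambda_{g-1}$ then contains the square of the top Chern class of one summand, and that square is zero by Mumford's relation. ∎

**(1.4)** We shall use the following fact three times. Let $D_1,\dots,D_n$ be smooth divisors in $X$. A class $\alpha\in H^\bullet(X)$ that vanishes on $X-\bigcup D_i$ is a sum of Gysin images of classes on the $D_i$ ([6], III, 8.2.8). By the projection formula, $\alpha\beta=0$ for every class $\beta$ that restricts to zero on each $D_i$.

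## 2. Twisted differentials

The conormal space of a subvariety of $\mathfrak M_g$ is a space of quadratic differentials, about which we know nothing except its dimension. The next lemma needs no more than that.

**(2.1) Lemma.** *Let $C$ be a smooth curve of genus $g$ with canonical bundle $K$, and let $A\subset H^0(K^2)$ be a subspace of dimension at most $g-2$. Then there are a nontrivial torsion line bundle $L$ and nonzero sections $\omega\in H^0(K)$ and $\eta\in H^0(K\otimes L^{-1})$ such that the sum*
$$A+\omega H^0(K)+\eta H^0(K\otimes L)\subset H^0(K^2)$$
*is direct.*

*Proof.* Up to scalars, a nonzero quadratic differential is divisible by only finitely many holomorphic differentials. So the pairs $([\omega],[q])\in\mathbb P H^0(K)\times\mathbb PA$ with $q\in\omega H^0(K)$ form a variety of dimension at most $\dim A-1<g-1$. We may therefore choose $\omega$ such that the sum $A'=A+\omega H^0(K)$ is direct.

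Since $\dim A'\le 2g-2$, no nonzero element of $A'$ vanishes on a general effective divisor $Z$ of degree $2g-2$. The map $Z\mapsto K(-Z)$ from $\operatorname{Sym}^{2g-2}C$ to $\operatorname{Pic}^0C$ is onto, and the torsion points are Zariski dense. So we can choose such a $Z$ for which $L=K(-Z)$ is torsion and nontrivial. Let $\eta$ be a section of $K\otimes L^{-1}$ with divisor $Z$. Every element of $\eta H^0(K\otimes L)$ vanishes on $Z$, so this space meets $A'$ trivially. ∎

**(2.2)** Consider a family $f:C\to B$ and a line bundle $L$ on $C$ with $L^{\ell}\cong\mathcal O_C$. The bundle $E_L=f_*(\omega_{C/B}\otimes L)$ is the $(1,0)$-part of a flat orthogonal summand of the first cohomology of the associated cyclic cover. It therefore carries a Hodge metric. Its rank $n$ is $g$ if $L$ is trivial, and $g-1$ if $L$ is nontrivial on the fibres.

Fix $b\in B$, and regard quadratic differentials on $C_b$ as linear forms on $T_bB$ by means of the Kodaira–Spencer map. The second fundamental form of $E_L$ is given by the multiplication
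$$E_{L,b}\otimes E_{L^{-1},b}\to H^0(K^2).$$
Let $(e_a)$ and $(\eta_k)$ be orthonormal bases of the two factors. By Griffiths' formula, the curvature matrix of $E_L$ is, up to a positive constant and transposition,
$$\Theta_{aa'}=\sum_k(\eta_ke_a)\wedge\overline{(\eta_ke_{a'})}.$$
Consequently the top Chern form of $E_L$ at $b$ is a positive multiple of
$$\int\ \prod_{a=1}^n \sqrt{-1}\,(\eta e_a)\wedge\overline{(\eta e_a)}\ d\gamma(\eta),\tag{$*$}$$
where $\gamma$ is the standard Gaussian measure on $E_{L^{-1},b}$. To see this, write $\eta=\sum z_k\eta_k$ and expand. The mean of $z_{k_1}\cdots z_{k_n}\bar z_{l_1}\cdots\bar z_{l_n}$ is the number of permutations $\sigma$ with $l_{\sigma(a)}=k_a$ for all $a$. Reordering the conjugate one-forms by $\sigma$ contributes its sign, and we obtain $\det(\sqrt{-1}\,\Theta)$. This is a version of the positivity computation of Bott and Chern [3].

We also need the following theorem of Mumford ([23], Theorems 1.4 and 3.1; see also Kollár [17], §5). Suppose that $B$ is the complement of a normal crossing divisor in a projective manifold, and that a polarized variation of Hodge structure of weight one on $B$ has unipotent local monodromy. Let $F$ be the $(1,0)$-part of a flat orthogonal summand. Then the Chern numbers of the canonical extension of $F$ are the integrals over $B$ of the corresponding products of Chern forms of the Hodge metric. Where the variation comes from a family of nodal curves, the canonical extension is given by the direct image of the dualizing sheaf.

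**(2.3) Theorem.** *For a complete model of dimension $2g-1+k$ with $k\ge0$ we have*
$$\int_X\lambda_g\lambda_{g-1}\lambda_1^k>0 .$$

*Proof.* Choose $b\in X-\Delta$ at which the period map is an immersion. Such a point exists by Torelli's theorem. The Kodaira–Spencer map is then injective at $b$, and the annihilator $A\subset H^0(K^2)$ of its image has dimension $g-2-k$. Let $L,\omega,\eta$ be as in (2.1), and let $\ell$ be the order of $L$.

The pair $(b,L)$ lies on a connected finite étale cover of $X-\Delta$ that parametrizes points of order $\ell$ in the Jacobians. The conclusion of (2.1) holds on an open subset of this cover. Passing to a complete model that is generically finite over $X$ multiplies our integral by a positive integer. So we may assume the following.

- The curve $C$ comes from a stable one-pointed curve $C'\to X$. It has the same Hodge bundle as $C$.
- The generic Jacobian has a rational point $L$ of order $\ell$, for which the conclusion of (2.1) holds on a nonempty open subset of $X$.
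- The cohomology of the cyclic cover defined by $L$ has unipotent local monodromy.

Over $X^c$ the line bundles on $C'$ of multidegree zero, rigidified along the section, are represented by an abelian scheme. Its $\ell$-torsion is finite étale over $X^c$. So $L$ extends to a line bundle on $C'|_{X^c}$ that is nontrivial on every fibre and satisfies $L^\ell\cong\mathcal O$. The cyclic cover extends with it, as an étale cover of a family of nodal curves.

Let $E_L$ now denote the canonical extension to $X$. Over $X^c$ it is the direct image of $\omega_{C'/X}\otimes L$, and the higher direct image of that sheaf vanishes. As $L$ has trivial rational Chern character, the Grothendieck–Riemann–Roch theorem gives
$$\operatorname{ch}(E_L)=\operatorname{ch}(E)-1\quad\text{on }X^c .$$
Put $F=E\oplus E_L$. Then the class
$$c_{g-1}(E_L)\,c_1(F)^k-2^k\lambda_{g-1}\lambda_1^k$$
vanishes on $X^c$. By (1.3), $\lambda_g$ vanishes on every component of $X-X^c$. Hence (1.4) gives
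$$2^k\int_X\lambda_g\lambda_{g-1}\lambda_1^k=\int_Xc_{2g-1}(F)\,c_1(F)^k .$$

We compute the right hand side with Chern forms. By $(*)$, the top Chern form of $F$ is an average, over all pairs $(\omega,\eta)$, of forms
$$\prod_{a=1}^{2g-1}\sqrt{-1}\,\alpha_a\wedge\bar\alpha_a .$$
Here the $\alpha_a$ are the products of $\omega$ with a basis of $H^0(K)$ and the products of $\eta$ with a basis of $H^0(K\otimes L)$. The form $c_1(F)$ is semipositive, so the integrand is everywhere nonnegative. It is positive at any point where the period map is an immersion and the conclusion of (2.1) holds. Indeed, $c_1(F)$ is positive definite there, and for $(\omega,\eta)$ in a nonempty open set the $\alpha_a$ are linearly independent on the tangent space. ∎

The class $\lambda_1$ on $X-\Delta$ is pulled back from a class in $H^2(\Gamma_g)$, which we also denote by $\lambda_1$.

**(2.4) Corollary.** *If a family has at least $2g$ moduli, then $\lambda_1$ restricts to a nonzero class on its monodromy group in $\Gamma_g$.*

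*Proof.* Otherwise $\lambda_1$ vanishes on $X-\Delta$ for an associated complete model. By (1.3) and (1.4) we then have $\lambda_g\lambda_{g-1}\lambda_1=0$ on $X$. This contradicts (2.3), since $k\ge1$. ∎

## 3. Transvections

In (3.1) and (3.2), $X$ is a complete model of dimension at least $2g-1$, and $G$ is its symplectic monodromy group. A *transvection with direction* $a\ne0$ is a map $x\mapsto x+c\langle x,a\rangle a$ with $c\neq0$.

**(3.1) Proposition.** *The group $G$ contains a transvection $1+N$ and an element $1+N'$ such that $N'$ is not a multiple of $N$ and $NN'=N'N=N'^2=0$.*

*Proof.* By (2.3), $\lambda_g\lambda_{g-1}\neq0$. Since $\lambda_g$ vanishes on $X^c$, (1.4) shows that $\lambda_{g-1}|_D\ne0$ for some component $D$ with $r_D>0$. By the first part of (1.3) we have $r_D=1$. By the third part there is a point $o\in D$ with $r(o)\ge2$.

Let $N$ be the logarithm of the monodromy around $D$ near $o$. It has rank one. As $V_o$ is the sum of the images of the $N_j$ at $o$, one of these is not a multiple of $N$. Take it for $N'$. ∎

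**(3.2) Lemma.** *The group $G$ is Zariski dense in $\mathrm{Sp}(V)$.*

*Proof.* After passing to a finite étale cover of $X-\Delta$, we may assume that the Zariski closure $\mathbf G$ of $G$ is connected. The group $G$ still contains a transvection. Let $a$ be its direction.

We first show that $V$ is irreducible. It is a semisimple $G$-module ([6], II, 4.2.6). In a decomposition into irreducibles, the transvection acts nontrivially on exactly one summand $V_1$, which is therefore an isotypic component. The projection onto $V_1$ is a central idempotent of $\operatorname{End}_G(V)$. This algebra carries a Hodge structure by the theorem of the fixed part, and the circle group acts on it by algebra automorphisms. Being connected, the circle fixes the central idempotents. So $V=V_1\oplus V_1^\perp$ is a decomposition of variations of Hodge structure.

Suppose that $V_1^\perp\ne0$. At a general point we get $H^0(K)=E_1\oplus E_2$ with both summands nonzero. The second fundamental form pairs $E_1$ and $E_2$ to zero, so the products of their elements lie in the conormal space $A$. A complex bilinear map $E_1\times E_2\to A$ without zero divisors forces
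$$\dim A\ge\dim E_1+\dim E_2-1=g-1$$
by Hopf's lemma. But $\dim A\le g-2$. Hence $V$ is irreducible.

The orbit $O=\mathbf G(\mathbb C)a$ is thus an irreducible variety that spans $V_{\mathbb C}$. Identify $\mathfrak{sp}(V_{\mathbb C})$ with $\operatorname{Sym}^2V_{\mathbb C}$. The Lie algebra of $\mathbf G$ contains $v^2$ for every $v\in O$, and $[v^2,w^2]$ is a fixed nonzero multiple of $\langle v,w\rangle vw$. The function $\langle v,w\rangle$ is nonzero on a dense subset of $O\times O$. So the Lie algebra contains $vw$ for all $v,w\in O$, and these elements span $\operatorname{Sym}^2V_{\mathbb C}$. ∎

**(3.3)** We use the following consequence of a theorem of Singh and Venkataramana [26]. It is Lemma 1 of [2] and Proposition 4.1 of [21].

*Let $g\ge2$. If a Zariski dense subgroup of $\mathrm{Sp}(2g,\mathbb Z)$ contains two transvections whose directions are linearly independent and orthogonal, then it has finite index.*

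**(3.4) Theorem.** *If a family has at least $2g-1$ moduli, then its symplectic monodromy group has finite index in $\mathrm{Sp}(V_{\mathbb Z})$.*

*Proof.* It suffices to treat a complete model. Let $N,N'$ be as in (3.1), and let $a$ be the direction of $1+N$. Put
$$q(x)=\langle x,Nx\rangle,\qquad q'(x)=\langle x,N'x\rangle,\qquad y(x)=q(x)N'x-q'(x)Nx .$$
Then $\langle x,y(x)\rangle=0$. The polynomial map $y$ is not identically zero. Otherwise $q\,dq'=q'\,dq$, so that $q'/q$ is constant and $N'$ is a multiple of $N$. The values of $y$ lie in the isotropic subspace $\operatorname{im}N+\operatorname{im}N'$. Hence $x$ and $y(x)$ are linearly independent for $x$ in a nonempty Zariski open set. By (3.2) we can choose such an $x$ in the orbit $Ga$.

Let $n>0$ be an integer such that $nq(x)$ and $nq'(x)$ are integers. The element
$$(1+N')^{nq(x)}(1+N)^{-nq'(x)}=1+nq(x)N'-nq'(x)N$$
of $G$ sends $x$ to $x+ny(x)$. So $G$ contains transvections with directions $x$ and $x+ny(x)$. These vectors are independent and orthogonal, and (3.3) applies. ∎

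## 4. The Torelli group

**(4.1)** From now on $g\ge3$. Let $I$ be the kernel of $\Gamma\to\mathrm{Sp}(V_{\mathbb Z})$, and put $I_1=I$ and $I_{k+1}=[I,I_k]$. Let $U=\wedge^3V/V$. This is an absolutely irreducible representation of $\mathrm{Sp}(V)$, not isomorphic to $V$, with an invariant symplectic form. We need three known results.

1. (Johnson [15].) The Torelli subgroup of $\Gamma_g$ is finitely generated, and the Johnson homomorphism identifies its first rational homology with $U$.
2. (Morita [22]; see also Hain and Reed [13].) There is a class $\nu\in H^1(\Gamma_g;U)$ that restricts to the Johnson homomorphism. The contraction of $\nu\cup\nu$ with the symplectic form of $U$ is a nonzero multiple of $\lambda_1$.
3. (Raghunathan [25].) If $G$ has finite index in $\mathrm{Sp}(V_{\mathbb Z})$, then $H^1(G;U)=H^1(G;V)=0$.

A section $s$ of the Jacobian of a family has a class in $H^1(B;V_{\mathbb Z})$, namely the obstruction to lifting it along the exponential map. For $p\in P$, let $\mu_p\in H^1(\Gamma;V)$ be the universal class of the section $(2g-2)x_p-K$.

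The restrictions of $\nu$ and the $\mu_p$ to $I$ define an equivariant isomorphism
$$H_1(I;\mathbb Q)\xrightarrow{\ \cong\ }U\oplus V^P\tag{$**$}$$
(compare [11]). Indeed, $I$ is an extension of the Torelli subgroup of $\Gamma_g$ by the pure braid group of $S$ on the set $P$. That braid group has first rational homology $V^P$, on which $\nu$ vanishes and $\mu_p$ is $2g-2$ times the $p$th projection. This extension also shows that $I$ is finitely generated.

**(4.2) Theorem.** *Let $H\subset\Gamma$ be the monodromy group of a family of $P$-pointed curves of genus $g\ge3$ with at least $2g$ moduli. The following are equivalent.*

1. *The image of $H$ in $\Gamma/I_k$ has finite index for every $k\ge1$.*
2. *The image of $H$ in $\Gamma/I_2$ has finite index.*
3. *There are no integers $n$ and $(m_p)_{p\in P}$, with the $m_p$ not all zero, such that $\sum_pm_px_p\sim nK$ on every fibre.*

*In particular, 1 always holds when $P$ is empty.*

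*Proof.* Clearly 1 implies 2.

Suppose that a relation as in 3 holds. Comparing degrees gives $\sum m_p=n(2g-2)$, so the section $\sum m_p((2g-2)x_p-K)$ is zero. Then $\sum m_p\mu_p$ vanishes on $H\cap I$. By $(**)$ it is a nonzero homomorphism from $I/I_2$ to the rational vector space $V$. So the image of $H\cap I$ in $I/I_2$ has infinite index, and 2 fails. Thus 2 implies 3.

Now assume 3. By (3.4), $G$ has finite index in $\mathrm{Sp}(V_{\mathbb Z})$. We claim that the image of $H\cap I$ spans $U\oplus V^P$.

The span is invariant under $G$, hence under $\mathrm{Sp}(V)$. If it is a proper subspace, then it is killed by a nonzero equivariant map to $U$ or to $V$. So there is a class $\xi$ that vanishes on $H\cap I$, where either $\xi=\nu$, or $\xi=\sum n_p\mu_p$ with integers $n_p$ that are not all zero. By the inflation–restriction sequence, $\xi|_H$ comes from the first cohomology of $G$, which is zero by (4.1). Hence $\xi|_H=0$.

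Suppose that $\xi=\nu$. Inflation is injective in degree one, so $\nu$ vanishes on the image of $H$ in $\Gamma_g$. By (4.1), so does $\lambda_1$. This contradicts (2.4).

Suppose that $\xi=\sum n_p\mu_p$. Then a positive multiple $s$ of the section $\sum n_p((2g-2)x_p-K)$ has zero class in $H^1(B;V_{\mathbb Z})$. So $s=\exp(\sigma)$ for a holomorphic section $\sigma$ of the bundle of Lie algebras. For every $d>0$, $\exp(\sigma/d)$ is a section of the finite étale cover of $B$ formed by the $d$-division points of $s$, and is therefore algebraic. Thus $s$ is divisible by every $d$ in the group of algebraic sections. Since $V^G=0$, the Jacobian has no constant part, and this group is finitely generated by the Lang–Néron theorem. Hence $s=0$, which contradicts 3. This proves the claim.

So the image of $H\cap I$ has finite index in the finitely generated abelian group $I/I_2$. The $j$-fold commutator defines a surjection
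$$(I/I_2)^{\otimes j}\to I_j/I_{j+1}.$$
Therefore $H\cap I_j$ has an image of finite index in $I_j/I_{j+1}$ for every $j\geq1$. As $G$ has finite index in $\Gamma/I$, assertion 1 follows. ∎

**(4.3)** The theorem can be restated in two ways. Let $Z\subset\mathfrak M_g$ be an irreducible subvariety of codimension at most $g-3$. Then the preimage of $Z$ in the quotient of Teichmüller space by $I_k$ has finitely many irreducible components, for every $k$.

Also, let $\pi=\pi_1(S-P)$, with lower central series $(\pi_k)$. The group $I$ acts unipotently on $H_1(S-P)$, so it has nilpotent image in $\operatorname{Out}(\pi/\pi_k)$. Under the conditions of (4.2), the monodromy group in $\operatorname{Out}(\pi/\pi_k)$ therefore has finite index in the image of the full mapping class group.

## 5. Level structures and examples

For a prime $\ell$, let $\Gamma(\ell)$ be the kernel of the action of $\Gamma$ on $H_1(S;\mathbb Z/\ell)$.

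**(5.1) Corollary.** *Suppose that a family satisfies the conditions of (4.2), and let $n$ be the index of the image of $H$ in $\Gamma/I_2$. Let $\ell>n$ be a prime. Then $H$ maps onto every finite quotient $Q$ of $\Gamma$ in which the image of $\Gamma(\ell)$ is an $\ell$-group.*

*Proof.* Let $H_Q$ and $J$ be the images of $H$ and $I$ in $Q$. The group $\Gamma$ is generated by Dehn twists, and their $\ell$th powers lie in $\Gamma(\ell)$. So $Q$ is generated by elements of $\ell$-power order. The subgroup $H_Q[J,J]$ has index at most $n<\ell$, so these generators act trivially on its cosets. Hence $H_Q[J,J]=Q$, and $H_Q\cap J$ maps onto $J/[J,J]$. Since $J$ is an $\ell$-group, it follows that $J\subset H_Q$. Thus $H_Q=Q$. ∎

This applies to the image of $\Gamma$ in $\operatorname{Out}(\Pi)$, where $\Pi$ is any characteristic finite quotient of $\pi$ of $\ell$-power order. So the base of the family stays irreducible in every connected component of the moduli space of curves with a level structure of type $\Pi$.

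**(5.2) Examples.** Theorem (4.2) applies to every irreducible component of an intersection of at most $g-3$ hypersurfaces in $\mathfrak M_g$, or in a finite étale cover of the moduli stack. It also applies to the locus of $d$-gonal curves for every $d\ge3$ for which that locus is nonempty. Condition 3 fails precisely for the families that lie in a stratum of meromorphic pluricanonical differentials or in a double ramification locus.

The hyperelliptic locus has dimension $2g-1$. Its monodromy group commutes with the hyperelliptic involution, which acts on $U$ as $-1$. The Johnson homomorphism therefore vanishes on $H\cap I$, and the image of $H$ has infinite index in $\Gamma_g/I_2$. So the bound $2g$ in (4.2) is sharp for every $g\geq 3$.

The double covers of elliptic curves have $2g-2$ moduli, and their monodromy preserves a plane in $V$. So the bound $2g-1$ in (3.4) is sharp as well.

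**(5.3)** The groups $I_k$ have trivial intersection, but our proof gives no bound on the index in $\Gamma/I_k$ that is independent of $k$. It also relies on (3.3), for which we know no analogue in the mapping class group. We therefore state the full Lefschetz property only as a conjecture.

**Conjecture.** *The monodromy group of an irreducible subvariety of $\mathfrak M_g$ of dimension at least $2g$ has finite index in $\Gamma_g$.*
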